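# Expanders of large girth are Hamiltonian in every degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge3$ we prove that a connected $d$-regular graph with $n$ vertices and spectral gap $\gamma$ is Hamiltonian if its girth is at least $C_d((\log\log n)^2+\log(1/\gamma))$. The gap may be arbitrarily small and the graph may be cubic. Consequently Lovász's conjecture holds for every vertex-transitive graph of degree $d$ and girth at least $C_d(\log\operatorname{diam})^2$, and no such cubic graph is a snark. In particular, all large connected Cayley graphs of finite simple groups with logarithmic girth are Hamiltonian.

## 1. Introduction

Two open problems are among the motivations of Kutnar and Marušič [15] for studying odd automorphisms of cubic symmetric graphs. The first is Lovász's problem. In Thomassen's form, it asks whether all but finitely many connected vertex-transitive graphs are Hamiltonian. The second is the conjecture of Alspach, Liu and Zhang [1] that every cubic Cayley graph is 3-edge-colourable. A Hamiltonian cubic graph is 3-edge-colourable, so Hamilton cycles address both.

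**Previous results.** The best general bound, due to Ma and Zhao [19], gives a cycle of length $cn$ in every connected vertex-transitive graph of order $n$. General criteria for a Hamilton cycle require large degree.

- Large connected vertex-transitive graphs of linear degree are Hamiltonian [6], as are large connected Cayley graphs of degree at least $n^{1-c}$ [2].
- Draganić, Montgomery, Munhá Correia, Pokrovskiy and Sudakov [7] proved that a $d$-regular graph is Hamiltonian if its nontrivial eigenvalues have modulus at most $d/C$, for a large constant $C$. It follows that $O(\log|G|)$ random elements of a group $G$ give a Hamiltonian Cayley graph.
- Bradač and Janzer [3] treat regular graphs with arbitrarily weak edge expansion $\gamma$, bipartite or far from bipartite, of degree at least $(\gamma^{-1}\log n)^C$.

In small degree, Hamiltonicity is known for random regular graphs [22] and for families with special structure, such as many cubic Cayley graphs of $(2,s,3)$-generated groups [10]. Large girth alone does not even imply 3-edge-colourability [13]. To our knowledge, no expansion criterion for Hamiltonicity was known in any small degree.

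**New results.**

**Theorem 1.** For every $d\ge3$ there is a constant $C_d$ with the following property. Let $X$ be a connected $d$-regular graph with $n$ vertices and girth $g$, and let $0<\gamma\le1$. Suppose that every adjacency eigenvalue $\lambda\ne\pm d$ satisfies $|\lambda|\le d-\gamma$. If
$$g\ge C_d\big((\log\log n)^2+\log(1/\gamma)\big),$$
then $X$ is Hamiltonian.

For each fixed degree, this covers all large Ramanujan graphs of Lubotzky–Phillips–Sarnak [18] and Morgenstern [20], including the cubic ones, since they have logarithmic girth.

The term $\log(1/\gamma)$ is optimal up to the constant. Indeed, joining two cubic graphs of logarithmic girth by a cut edge, after subdividing one edge in each, gives a non-Hamiltonian cubic graph with $g\ge c\log n$ and $\gamma\ge n^{-O(1)}$.

**Corollary 2.** A connected vertex-transitive graph $X$ of degree $d\ge 3$ and order $n$ is Hamiltonian if its girth is at least $C'_d((\log\log n)^2+\log\operatorname{diam}X)$. In particular, girth at least $C''_d(\log\operatorname{diam}X)^2$ suffices.

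**Corollary 3.**

(a) For every $c>0$, all but finitely many connected Cayley graphs of nonabelian finite simple groups $G$ with girth at least $c\log|G|$ are Hamiltonian.

(b) If $G$ is simple of Lie type, girth at least $C(\log\log|G|)^2$ suffices, where $C$ depends only on the rank and the degree.

(c) Let $G$ be an alternating group or a simple group of Lie type of bounded rank. The Cayley graph defined by two random elements is Hamiltonian with probability tending to $1$ as $|G|\to\infty$.

The two conjectures remain open in general. Our results say nothing about graphs with very short cycles.

**Outline.** We embed a sparse subgraph $H$ that can merge all cycles of a suitable 2-factor that meet it (§3). We then construct a random 2-factor whose local conditional probabilities can be computed by switching along long random alternating cycles (§§4–5). This 2-factor may have many cycles missing $H$. However, around every vertex, it behaves well in all but $O(\log n)$ directions (§6). That allows us to destroy all these cycles simultaneously (§7).

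The use of $H$ follows the absorption method, and our ladder is a variant of gadgets in [12, 14]. The local weights in §5 are those of Sampford sampling [23]. For perfect matchings they reduce to the weights $y(1-y)$ of Schrijver's permanent inequality [24].

## 2. Conventions and tools

Fix $d$ and put $b=d-1$. The positive constants $c,C$, and all implied constants, depend only on $d$. Let $X$ be as in Theorem 1, and set
$$T=\big\lceil\gamma^{-1}\exp((\log\log n)^2)\big\rceil,\qquad r=\lceil5\log_2T\rceil .$$
We may assume $g\ge C_0\log T$, where $C_0$ is chosen after all other constants. Since $g=O(\log n)$, both $n$ and $\gamma T/\log n$ are large, and $g\le T$. Moreover, $1/n$ and $e^{-cg}$ are smaller than any fixed power of $1/T$. Note that $b^{-r}\le T^{-5}$ and $C^r=T^{O(1)}$.

A *class* is a side of $X$ if $X$ is bipartite, and is $V(X)$ otherwise. We write NB for non-backtracking. We use three standard facts.

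**(F1)** Two distinct NB walks with the same ends have total length at least $g$. In particular, an NB walk of length less than $g/2$ is the unique geodesic between its ends.

**(F2)** Let $\kappa$ be the number of classes and let $\ell\ge T$. Unless bipartiteness forbids such walks, the number of NB walks of length $\ell$ with prescribed first and last arcs is
$$(1+O(n^{-2}))\,\kappa\, b^{\ell-1}/(dn).$$

Indeed, by [17, Proposition 3.1] the non-backtracking matrix is unitarily similar to a block diagonal matrix with triangular blocks of size at most two and bounded entries. Its eigenvalues are $\pm1$ and the roots of the polynomials $x^2-\lambda x+b$. Apart from $b$, and $-b$ in the bipartite case, they have modulus at most $b-c\gamma$.

**(F3)** (Lovász local lemma.) Consider finitely many events determined by independent random variables. Suppose that, for each event, the probabilities of all events sharing a variable with it, itself included, sum to at most $1/4$. Then with positive probability none occurs.

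## 3. The absorber

Let $t=4T$. A *ladder* consists of a cycle with vertices $z_i$, $i\in\mathbb Z_{2t}$, and, for each $2\le i\le t-1$, a new path of length $2t$ (a *rung*) from $z_i$ to $z_{-i}$.

Take $K=\lfloor nb^{-10r}\rfloor$ ladders in cyclic order. Join $z_t$ of each ladder to $z_0$ of the next by a new path of length $2t$ (a *link*). The resulting graph $H_0$ is bipartite, has maximum degree three, and has at most $n/T$ vertices.

**Lemma 4.** $X$ contains a copy $H$ of $H_0$ such that every path of length at most $4r+1$ between vertices of $H$ lies in $H$.

*Proof.* We construct a random locally injective homomorphism $\varphi:H_0\to X$. For each ladder, choose the image of $z_0$ uniformly in a fixed class, and choose distinct images of its three edges uniformly. Then map the cycles, and then the rungs and links, to uniformly random NB walks compatible with the earlier choices and with local injectivity.

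There are at most $n$ such walks. By (F2), the law of $\varphi$ is therefore within a factor $1+o(1)$ of uniform on the locally injective homomorphisms that respect the chosen class.

Fix $p,q\in V(H_0)$. Delete the interiors of all rungs whose interiors contain neither $p$ nor $q$. Next, in each remaining rung, in each of the $K$ cycles, and in one link, delete the interior of a subpath of length $T$. Choose these subpaths so that their interior vertices have degree two and differ from $p,q$. This is possible because at most six vertices need to be avoided in a path or cycle of length $8T$.

What remains is a tree containing $p$ and $q$. By (F2), all admissible maps of this tree have the same number of extensions to $H_0$, up to a factor $1+o(1)$. So, up to such a factor, the path from $p$ to $q$ in this tree is mapped to a uniform NB walk.

A *unit* is a ladder together with the interior of the following link. If $\operatorname{dist}_{H_0}(p,q)>g/2$, then (F1) and (F2) give
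$$\mathbb P\big(\operatorname{dist}_X(\varphi p,\varphi q)\le4r+1\big)\le
\begin{cases}Cb^{4r-g/4}&\text{always},\\ Cb^{4r}/n&\text{if their units are distinct and not consecutive.}\end{cases}$$

Group the randomness into one independent variable per ladder, so that the image of each unit depends on two variables. The displayed events that involve a given variable have total probability at most
$$CT^4b^{4r}\big(b^{-g/4}+K/n\big)<1/16 .$$
By (F3), we can avoid all of them.

Thus, if $\varphi p$ and $\varphi q$ are joined by a path of length at most $4r+1$, possibly zero, then $\operatorname{dist}_{H_0}(p,q)\le g/2$. By (F1), that path is the image of a geodesic of $H_0$. This proves both injectivity and the lemma. ∎

The *depth* of a vertex is its distance from $H$. By Lemma 4, $H$ is induced, and:

**(H)** A vertex of depth $i$, where $1\le i\le2r$, has one neighbour of depth $i-1$ and $b$ neighbours of depth $i+1$.

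So once the depth along an NB walk increases in this range, it keeps increasing until it reaches $2r+1$.

At the vertices $z_1$ and $z_{-1}$ of each ladder, choose one edge leaving $H$ and call it a *port*. The *prescribed* edges are the ports, the edges of the rungs and links, and the edges $z_{2i}z_{2i+1}$. Every vertex of $H$ lies on exactly two prescribed edges.

**Lemma 5.** If a 2-factor contains all prescribed edges and each of its cycles meets $H$, then $X$ is Hamiltonian.

*Proof.* The prescribed edges cover each ladder by two paths. One is $z_0z_1$. The other runs from $z_{-1}$ to $z_t$ through all the rungs, visiting $z_{-1},z_{-2},z_2,z_3,z_{-3},\dots$.

Replacing the edges $z_{2i}z_{2i+1}$ by the edges $z_{2i-1}z_{2i}$ covers the ladder by $z_0z_{-1}$ and a path from $z_1$ to $z_t$. If the two original paths lie on different cycles, this replacement merges those cycles.

Process the ladders in turn, making the replacement exactly when the two paths lie on different cycles. Afterwards each ladder lies on one cycle. Because of the links, all of $H$ lies on one cycle, and there is no other cycle. ∎

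## 4. A fractional 2-factor

Define edge weights $y^0$ as follows. An edge meeting $H$ has weight $1$ if it is prescribed and $0$ otherwise. In the tree hanging from an edge of weight $y_0$ that leaves $H$, give the edges between depths $i$ and $i+1$ the weight
$$y_i=\frac{2-y_{i-1}}b=\frac2d+\Big(y_0-\frac2d\Big)\Big(-\frac1b\Big)^i\qquad(1\le i\le r).$$
All other edges have weight $2/d$. The weights at each vertex sum to $2$, apart from an error of at most $T^{-5}$ at depth $r+1$.

If $d\ge4$, let $W=V(H)$. If $d=3$, let $W$ also contain the vertices of depth one that are not on ports. Put $Y=X-W$. Edges meeting $W$ are *frozen* and have weight $0$ or $1$. Edges of $Y$ are *free* and have weight in $[1/d,3/4]$.

A vertex of $Y$ with a neighbour in $W$ is a *rim vertex*. It has depth at most two and exactly one neighbour in $W$. By (H), visits to rim vertices along an NB walk in $Y$ are more than $r$ steps apart.

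Let $\widetilde X$ be $X$ if $X$ is bipartite, and its bipartite double cover otherwise. Its Laplacian has spectral gap at least $\gamma$. Let $\widetilde Y$ be the preimage of $Y$. For a function $\psi$ on a graph, write $\mathcal E(\psi)=\sum_{uv}(\psi(u)-\psi(v))^2$, summed over the edges.

**Lemma 6.** The Laplacian of $\widetilde Y$ has spectral gap at least $c\gamma$.

*Proof.* Let $\psi$ have sum zero on $\widetilde Y$, and extend it by zero to $\widetilde X$. Then
$$\gamma\|\psi\|^2\le\mathcal E_{\widetilde Y}(\psi)+\sum_{v\text{ rim}}\psi(v)^2.$$
The rim vertices are the roots of disjoint complete $b$-ary trees of height $r$ in $\widetilde Y$. On one such tree $U$, let $m_i$ be the mean of $\psi$ at distance $i$ from the root $v$. By Cauchy–Schwarz,
$$|m_i-m_{i-1}|^2\le b^{-i}\mathcal E_U(\psi),\qquad m_r^2\le b^{-r}\|\psi|_U\|^2 .$$
Hence $\psi(v)^2\le C\mathcal E_U(\psi)+2b^{-r}\|\psi|_U\|^2$. Sum over $v$ and use $2b^{-r}\le\gamma/2$. ∎

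**Lemma 7.** By changing each free weight by $O(T^{-4})$, we can obtain weights $y$ that sum to exactly $2$ at every vertex.

*Proof.* Define $\chi(v)=\pm(2-\sum_{e\ni v}y^0_e)$ on $\widetilde Y$, with the sign given by the side of $v$. Since the sides of $\widetilde X$ have equal size, $\chi$ has sum zero.

Let $\mathcal L$ be the Laplacian of $\widetilde Y$ and put $\psi=\int_0^\infty e^{-s\mathcal L}\chi\,ds$, so that $\mathcal L\psi=\chi$. By Lemma 6,
$$\|e^{-s\mathcal L}\chi\|_\infty\le T^{-5}\min\big(1,\sqrt{2n}\,e^{-c\gamma s}\big),$$
and therefore $\|\psi\|_\infty\le T^{-4}$. Add $\psi(u)-\psi(v)$ to each edge $uv$ of $\widetilde Y$, where $u$ is on the positive side. This corrects all vertex sums. Finally, average over the lifts of each edge of $Y$. ∎

All free weights now lie in $[1/(2d),1-1/(2d)]$. Let $\Omega$ be the set of 2-factors of $X$ that agree with $y$ on the frozen edges. Each member of $\Omega$ contains all prescribed edges.

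**Lemma 8.** $\Omega$ is nonempty.

*Proof.* Let $q(v)\in\{1,2\}$ be the sum of the free weights at $v\in V(Y)$. We need a $q$-factor of $Y$. The convex hull of the $q$-factors is described by the degree equations, the bounds $0\le x_e\le1$, and the inequalities
$$\sum_{e\in\partial U\setminus J}x_e+\sum_{e\in J}(1-x_e)\ge1$$
for $U\subseteq V(Y)$ and $J\subseteq\partial U$ with $q(U)+|J|$ odd [25, Chapter 33]. Here $\partial U$ is the edge boundary in $Y$. We check these inequalities for $y$.

An even number of edges of weight $1$ leave $W$, so $q(V(Y))$ is even. Passing to the complement if necessary, we may assume $|U|\le|V(Y)|/2$. The inequality is immediate if $|\partial U|\ge2d$. Otherwise Lemma 6 gives $|U|\le C/\gamma$.

In that case $Y[U]$ is a forest. Suppose it contains a cycle. Take a subpath of length $\lfloor g/4\rfloor$ and $2d$ interior vertices of it that are not rim vertices. The NB walks in $Y$ of length at most $g/8$ that leave the subpath at these vertices form $2d$ disjoint trees. Each tree has at least $2^{g/20}>|U|$ vertices, so contains an edge of $\partial U$. This contradicts $|\partial U|<2d$.

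Since $Y[U]$ is a forest, the degree equations at $U$ are totally unimodular. So, on the edges meeting $U$, the vector $y$ is a convex combination of $0/1$ solutions. Each of these satisfies the inequality by parity. ∎

## 5. Alternating walks and a random 2-factor

For $F\in\Omega$, put $a_F(e)=|\mathbf 1_F(e)-y_e|$. This vanishes on frozen edges. For $v\in V(Y)$, put
$$D_F(v)=\sum_{e\ni v,\ e\in F}a_F(e)=\sum_{e\ni v,\ e\notin F}a_F(e)\in[c,2].$$
We omit the subscript when $F$ is fixed.

An *alternating walk* is a random walk in $Y$ that uses edges in $F$ and edges outside $F$ alternately. At $v$, it chooses an edge $e$ of the required type with probability $a(e)/D(v)$. It may start with either type. It is an NB walk and has the following two properties.

**(A1)** Given its past, it takes $m$ specified further steps with probability at most $Ce^{-cm}$. Indeed, every $F$-step from a non-rim vertex has two options, each of probability at least $c$.

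**(A2)** A given walk from $u$ to $z$ has $D(z)/D(u)$ times the probability of its reverse.

Let $u\ne z$ be vertices of $Y$ in the same class. Start an alternating walk at $u$ with an edge outside $F$. Run it for three *blocks* of $2N_1,2N_2,2N_3$ steps, where the $N_i$ are independent with law $\mathrm{Bin}(T,1/2)$. The *bridge* from $u$ to $z$ is this walk conditioned to end at $z$.

The two *free walks* associated with the bridge are independent alternating walks of length $6T$. One starts at $u$ with an edge outside $F$, and the other starts at $z$ with an edge of $F$. Let $\Sigma_F$ be the sum of $D_F$ over the vertices of $Y$ in the class of $u$.

**Lemma 9.**

(i) The event on which the bridge is conditioned has probability $(1+O(n^{-2}))D(z)/\Sigma$.

(ii) Suppose an event is witnessed by the vertices or edges at one or two positions of the bridge. Its probability is at most $6$ times the probability that the two free walks together contain such a witness.

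*Proof.* Let $P_+$ and $P_-$ be the transition operators for steps outside and inside $F$. Both are self-adjoint contractions of $\ell^2(D)$. Put $P=P_+P_-$. One block has kernel $\Pi=((I+P)/2)^T$.

Let $\psi$ have $D$-mean zero on the class, and put $\chi=P_-\psi$. Regard $\psi$ and $\chi$ as functions on the two sides of $\widetilde Y$. Expanding the squares and then using Lemma 6 gives
$$2\langle\psi,(I-P)\psi\rangle_D=\sum_{vw\in E(\widetilde Y)}a(vw)\big(\psi(v)-\chi(w)\big)^2\ge c\gamma\|\psi\|_D^2 .$$
Also
$$\big\|\tfrac12(I+P)\psi\big\|_D^2\le\|\psi\|_D^2-\tfrac12\langle\psi,(I-P)\psi\rangle_D .$$
Thus $\Pi$ has norm at most $e^{-c\gamma T}\le n^{-3}$ on functions of mean zero. It follows that
$$\Pi(v,w)=(1+O(n^{-2}))D(w)/\Sigma$$
for all $v,w$ in the class. This proves (i).

Delete one specified block of the bridge. Consider a given part before it, ending at $v$, and a given part after it, starting at $w$. By (A2), their joint probability is the probability of the first part, times that of the reverse of the second, times
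$$\frac{\Pi(v,w)D(z)}{D(w)\,\Pi^3(u,z)}\le2 .$$
So their joint law is at most twice that of suitable initial pieces of the free walks. Any two positions survive at least one of the three deletions, which proves (ii). ∎

Define a probability measure on $\Omega$ by
$$\mu(F)\ \propto\ \prod_{v\in V(Y)}D_F(v)\Big/\prod_{e\in E(Y)}a_F(e).$$
Write $F_v$ for the pair of edges of $F$ at $v$.

**Lemma 10 (local law).** For every constant $A$ there is $R=O_A(\log T)$ such that the following holds. Let $S\subseteq V(X)$ with $|S|\le T^A$, and let $v\in V(Y)\setminus S$ have a neighbour $p\in S$. Suppose every path of length at most $R$ from $v$ to $S$ begins with $vp$. Condition $\mu$ on any feasible values of $F_s$, $s\in S$.

Call a pair of edges at $v$ *compatible* if it agrees with the status of $vp$ and of the frozen edges. Then $F_v$ equals each compatible pair with probability at least $c$, where $c$ does not depend on $A$. If $v$ has depth greater than $r$, each compatible pair has at least $1-1/T$ times its probability under the uniform distribution on compatible pairs.

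*Proof.* Consider compatible pairs $I$ and $I'=I-e+f$, where $e=vu$ and $f=vz$. Both edges are free and differ from $vp$. For an $F$-alternating cycle $Z$ in $Y$, set
$$w_F(Z)=\prod_{e'\in E(Z)}a_F(e')\Big/\prod_{x\in V(Z)}D_F(x).$$
All factors belonging to $Z$ cancel in the product $\mu(F)w_F(Z)$. Hence
$$\mu(F)\,w_F(Z)=\mu(F\triangle Z)\,w_{F\triangle Z}(Z).\tag{1}$$

Fix any $F$ with $F_v=I$. We claim that, with probability $1-O(T^{-2})$, the bridge from $u$ to $z$ together with $e$ and $f$ forms a cycle avoiding $S$. By Lemma 9(ii), it suffices to examine the two free walks. Together with $e$ and $f$, they form one NB walk through $v$.

If two positions on this walk coincide, the one farther from $v$ is at least $g/2$ steps from $v$. By (F1), the coincidence determines the last $\lfloor g/4\rfloor$ steps leading to it. By (A1), the total probability of a coincidence is $O(T^2e^{-cg})$.

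The walk cannot meet $S$ within $R$ steps of $v$. Meeting a given vertex of $S$ at a given later time determines the preceding $R$ steps. So it meets $S$ with probability $O(T^{A+1}e^{-cR})$. A suitable choice of $R$ proves the claim.

Put $\nu(2m+2)=\mathbb P(N_1+N_2+N_3=m)$. Sum over the $F$-alternating cycles $Z$ in $Y$ that contain $e,f$ and avoid $S$. The claim and Lemma 9(i) give
$$\Sigma_F\sum_Z\nu(|Z|)\,w_F(Z)=(1+O(T^{-2}))\frac{(1-y_e)y_f}{D_I},\tag{2}$$
where $D_I$ is the value of $D_F(v)$ when $F_v=I$.

The map $(F,Z)\mapsto(F\triangle Z,Z)$ is a bijection between these pairs for $I$ and the corresponding pairs for $I'$. It preserves the conditioning. When $\nu(|Z|)>0$, it changes $\Sigma_F$ by a factor $1+O(T/n)$. Multiply (2) by $\mu(F)$, sum over $F$, and apply (1). For the conditional probabilities, this gives
$$\mathbb P(F_v=I)\frac{(1-y_e)y_f}{D_I}=(1+O(T^{-2}))\,\mathbb P(F_v=I')\frac{(1-y_f)y_e}{D_{I'}} .$$
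Any two compatible pairs are connected by at most two such exchanges, which proves the first assertion. At depth greater than $r$, all weights at $v$ equal $2/d+O(T^{-4})$, which proves the second. ∎

## 6. Few bad directions at every vertex

Let $\pi:\mathbb T\to X$ be the universal cover. Lift $H$, $Y$, $F$, depth and alternating walks to the tree $\mathbb T$.

A *segment*, in $X$ or in $\mathbb T$, is a component of $F-V(H)$. A segment of $X$ is either a path attached to $H$ by a port at each end, or a cycle. We call such cycles *stray*. They lift to infinite lines.

Put
$$k=\lceil\log n\rceil,\qquad j=\lceil\log_2(2k+1)\rceil,\qquad\rho=4j,$$
and let $h\in\{\rho,\,10\rho j-1\}$. Then $h=O(\log T)$.

Root $\mathbb T$ at a vertex $o$. The *level* of a vertex is its distance from $o$, and *downward* means away from $o$. Let $B$ be the ball of radius $h$ about $o$. The vertices at level $h+1$ are its *gates*. The *cone* of a gate consists of the gate and its descendants.

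The *probe* of a gate $x$ is the random set built by the following five steps. Everything takes place inside the cone of $x$: walks stop when they would leave it, and segments and neighbourhoods are intersected with it. A walk from a vertex outside $Y$ consists of that vertex alone.

1. Run two alternating walks of length $6T$ from $x$, one of each starting type.
2. Add all segments that meet these walks.
3. From every vertex obtained so far, run two new such walks.
4. Add all vertices within distance $\rho+1$ of the current set.
5. Add all segments that meet the current set.

All walks are independent given $F$. To *test* a set of one or two gates, construct their probes. The test *succeeds* if every segment encountered has at most $L$ vertices in the cone, and $\pi$ is injective on the union of $B$ and the probes.

**Proposition 11.** There are $L=T^{O(1)}$, $\theta=e^{-cg}$ and $F\in\Omega$ with the following property. For every $o$ and both values of $h$, one can declare at most $2k$ gates *dirty*, and the others *clean*, so that every test of one or two clean gates fails with probability at most $\theta$.

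*Proof.* Take $F\sim\mu$. Fix $o$, $h$, and $k$ disjoint sets of one or two gates, and run their tests independently given $F$. We shall prove that
$$\mathbb P(\text{all $k$ tests fail})\le\theta^{2k}.\tag{3}$$

This suffices. By Markov's inequality, the probability that $F$ makes all $k$ conditional failure probabilities exceed $\theta$ is at most $\theta^k$. Up to deck transformations, there are at most $2nT^{O(k)}$ choices of $o$, $h$ and the sets. Since $k\ge\log n$, we have $2n(T^{O(1)}\theta)^k<1$. So for some $F$, no ball has $k$ disjoint sets with failure probability above $\theta$. For each ball, take a maximal disjoint family of such sets and declare its gates dirty.

**The exploration.** To prove (3), run the tests one after another while revealing $F$ gradually. To *reveal* $x\in\mathbb T$ means to learn $F_{\pi x}$. First reveal $B$. Then reveal vertices one at a time as the probes reach them, always parent before child. The revealed vertices form a subtree. Whenever a probe enters a new segment, immediately follow that segment downward to its ends, in at most two directions.

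We choose $L=T^{O(1)}$ in Claim 1 below, and never follow a segment beyond $L+1$ vertices. The total number of revealed vertices and walk steps is then at most $M=T^{O(1)}$. Let $R$ be given by Lemma 10 for sets of size $M$. The choice of $L$ will not depend on $M$ or $R$.

Put $g'=\lfloor g/4\rfloor$. Two vertices $x,x'$ *clash* if
$$\operatorname{dist}_X(\pi x,\pi x')\le R<\operatorname{dist}_{\mathbb T}(x,x').$$
By (F1), their distance in $\mathbb T$ is then at least $g-R$. A vertex $x$ *returns* if
$$\operatorname{dist}_X(\pi x,\pi o)\le g'<\operatorname{dist}_{\mathbb T}(x,o).$$
A vertex is *unsafe* if it returns or clashes with a revealed vertex. No vertex of $B$ returns, and no two vertices of $B$ clash.

*Abort* the current test if a segment exceeds $L$ vertices, or if the next vertex to be revealed is unsafe. Do not reveal that unsafe vertex. Continue with the next test, keeping all information obtained so far.

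Distinct vertices with the same projection clash, so a test that is not aborted succeeds. It is therefore enough to show that each test is aborted with probability at most $e^{-cg}$, conditionally on the earlier exploration.

Lemma 10 applies whenever we reveal a safe vertex $x$ of $Y$ outside $B$, with $S$ the projection of the revealed tree. Indeed, if $x'$ is revealed and $\pi x'$ is within distance $R$ of $\pi x$, then $\operatorname{dist}_{\mathbb T}(x,x')\le R$. The only short path from $\pi x$ to $\pi x'$ is then the projected tree geodesic, which begins with the edge to the parent of $x$.

**Claim 1.** For a suitable $L=T^{O(1)}$, the conditional probability that a segment continues downward through $\lfloor L/3\rfloor$ safe vertices without reaching a port is at most $e^{-T}$.

*Proof.* The segment projects to a random NB walk in $X$. By Lemma 10, every continuation permitted by the frozen edges has conditional probability at least $c$. At depth greater than $r$, every continuation has probability at least $(1-1/T)/b$. If the test is aborted, extend this walk artificially by uniform permitted steps, so that these bounds always hold.

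By (H), within $4r$ steps the walk reaches a port or a vertex of depth greater than $2r$. In the second case, fix a port. Consider the NB walks of length $\ell\in\{3T,3T+1\}$ that begin with the current arc and end by entering $H$ along that port. For a suitable parity of $\ell$, there are at least $cb^\ell/n$ of them, by (F2).

Choose one of these walks uniformly. By (F2), its first half and its reversed second half each have law at most a constant times that of a uniform NB walk with the same first arc. By (H), a walk can get from depth greater than $2r$ to depth $r$ only by descending from $2r$ to $r$ in consecutive steps. For either half this has probability $O(Tb^{-r})$. The reversed second half begins by ascending to depth $2r+1$. So at least half of our walks have depth greater than $r$ except at their last $r+1$ vertices.

Each of these walks is followed with probability at least $c^r((1-1/T)/b)^\ell$. Sum over the walks and over all ports. From any history, a port is reached within $4T$ steps with probability at least $c^{r+1}K/n\ge T^{-C}$. Iterating proves the claim. ∎

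Put $m=\lfloor g/20\rfloor$.

**Claim 2.** At any moment in a test, fix a downward path $Q$ of $m-1$ unrevealed vertices. The conditional probability that all of $Q$ is revealed during this test is at most $T^{O(1)}e^{-cg}$.

*Proof.* Suppose the last vertex of $Q$ is revealed. It is reached from a gate by a concatenation of at most five paths, one from each step of the probe. These paths cover $Q$, so one of them contains a subpath $Q'$ of $Q$ with $\lfloor m/6\rfloor$ edges. That path does not come from step 4, since $\rho+1<\lfloor m/6\rfloor$. Fix one of the at most $m$ choices of $Q'$.

By (A1), the probability that one of the alternating walks traverses $Q'$ is at most $CMe^{-cm}$.

The other possibility is that $Q'$ lies in a segment. Then $Q'$ avoids $H$, and by (H) at least half of its interior vertices have depth at least three. They are revealed in downward order. At each of them, given that the parent edge is in $F$, Lemma 10 shows that the next edge of $Q'$ is in $F$ with probability at most $1-c$. So this case has probability at most $e^{-cm}$. ∎

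**Claim 3.** The conditional probability that a test encounters an unsafe vertex is at most $T^{O(1)}e^{-cg}$.

*Proof.* At any moment, consider an ordered pair $(v,v')$ of revealed vertices with $m\le\operatorname{dist}_X(\pi v,\pi v')<g/2$. Lift the geodesic from $\pi v$ to $\pi v'$, starting at $v$. Call the first $m-1$ vertices after $v$ a *critical path* if they are all unrevealed. At most $M^3$ critical paths arise during the test. By Claim 2, it suffices to show that one of them is completely revealed before an unsafe vertex is encountered.

Let $x$ be the unsafe vertex and $p$ its parent. First, the level of $x$ exceeds $g'-R$. Otherwise $x$ does not return, so it clashes with a revealed vertex $x'$. Then $\pi x'$ is within distance $g'$ of $\pi o$. Since $x'$ does not return, its level is at most $g'$. This gives $\operatorname{dist}_{\mathbb T}(x,x')\le2g'<g-R$, a contradiction. In particular, $x$ has more than $2m$ ancestors in its cone.

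Suppose that $x$ returns. Its level is at least $g-g'$ by (F1). Since $p$ does not return, the geodesic from $\pi x$ to $\pi o$ does not begin with the edge to $\pi p$. Let $v$ be the $m$th ancestor of $x$. The projected path from $v$ to $x$, followed by that geodesic, is an NB walk of length at most $m+g'<g/2$. Thus, when $v$ was revealed, the pair $(v,o)$ defined a critical path, and this path has since been revealed.

Suppose instead that $x$ clashes with a revealed vertex. Choose such a vertex $x'$ with $\operatorname{dist}_X(\pi x,\pi x')$ minimal. Let $\Gamma$ be the geodesic from $x$ to $x'$ in $\mathbb T$, and let $\Gamma'$ be the geodesic from $\pi x$ to $\pi x'$ in $X$. Since $p$ does not clash with $x'$, the path $\Gamma'$ is nontrivial and its first edge differs from that of $\pi\Gamma$. By minimality, their last edges also differ. So $\pi\Gamma$ and $\Gamma'$ form a closed walk with no backtracking.

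At least $2m$ vertices of $\Gamma$ lie in the cone of $x$, and these were unrevealed at the start of the test. Consider the moment when exactly $2m$ vertices of $\Gamma$ were unrevealed. Its revealed vertices then formed a nonempty subpath, with ends $v,v'$. The rest of the closed walk is an NB walk between $\pi v$ and $\pi v'$ of length at most $2m+R<g/2$, so it is their geodesic. One of the two unrevealed ends of $\Gamma$ had at least $m$ vertices. Hence $(v,v')$ or $(v',v)$ defined a critical path, and this path has since been revealed. ∎

By Claims 1 and 3, each test is aborted with conditional probability at most
$$2Me^{-T}+T^{O(1)}e^{-cg}\le e^{-cg/2}.$$
This proves (3) and the proposition. ∎

## 7. Proof of Theorem 1

Fix $F$ as in Proposition 11. We first choose well-separated places at which to open the stray cycles.

**Lemma 12.** One can choose a *centre* on every stray cycle so that all centres have depth greater than $\rho+3$ and pairwise distance greater than $2\rho+2$.

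*Proof.* It suffices to prove the following statement. In every nonempty family $\mathcal C$ of stray cycles, some member has a vertex of depth greater than $\rho+3$ at distance greater than $2\rho+2$ from all other members. We can then choose that vertex, remove its cycle from the family, and repeat.

Suppose the statement fails for $\mathcal C$. Call a vertex of $\mathbb T$ *live* if it projects onto a member of $\mathcal C$, and root $\mathbb T$ at a live vertex. We show that every live vertex $x$ has two live descendants exactly $10\rho$ levels below it.

Follow the line of $x$ downward. By (H), at most $2\rho+5$ consecutive vertices have depth at most $\rho+3$. So the line has a vertex $w$ of greater depth between $2\rho+3$ and $4\rho+8$ levels below $x$. By assumption, a different live line has a vertex $w'$ within distance $2\rho+2$ of $w$. This $w'$ is a descendant of $x$, at most $6\rho+10\le10\rho$ levels below it. Following the two disjoint lines downward gives the required descendants.

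Level $10\rho j$ therefore contains at least $2^j>2k$ live vertices. They are gates for $h=10\rho j-1$. Each has an infinite segment in its cone, so each is dirty. This is a contradiction. ∎

From now on, a *ball* is the ball of radius $\rho$ about a centre. We identify it and its gates with a lift, and take clean and dirty gates from Proposition 11 with $h=\rho$. The balls together with their gates are disjoint, and they lie in $Y$.

**Lemma 13.** Let $B$ be a ball with centre $o$. We can change $F$ on the edges meeting $B$ so that:

(i) every vertex of $B$ has degree two, and the edges to dirty gates are unchanged;

(ii) every resulting path through $B$ from gate to gate either has a clean end, or is a path of $F$ avoiding $o$;

(iii) the number of chosen edges from $B$ to its gates is unchanged.

*Proof.* We prove the following statement by induction on $i\le j$. Let $x$ have level $\rho+1-4i$, with fewer than $2^i$ dirty gates among itself and its descendants. For either status of its parent edge, the edges below $x$ can be chosen so that:

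- (i) holds at and below $x$;
- the path entering along the parent edge, if that edge is chosen, ends at a clean gate;
- every other path in this subtree has a clean end or is a path of $F$.

For $i=0$, the vertex $x$ is a clean gate and there is nothing to prove.

Let $i\ge1$. At most one vertex four levels below $x$ has $2^{i-1}$ or more dirty gates in its subtree. Call it $x^*$, choosing $x^*$ arbitrarily if there is none. Keep $F$ on the parent edge of $x^*$ and everywhere below $x^*$.

On the four-edge path from $x$ to $x^*$, choose the first and third edges and omit the second. Each of the first four vertices now has one or two chosen edges, and has $d-2\ge1$ undecided edges. Working downward, complete all degrees in these four levels to two. Then apply induction at all the other vertices four levels below $x$.

The path entering along the parent edge of $x$ cannot reach $x^*$, so it ends at a clean gate. Any other path meeting these four levels leaves them downward twice, at most once through $x^*$. So it has a clean end. This completes the induction.

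Keep the edges at $o$, and apply the case $i=j$ to its children. This gives (i) and (ii). The degree conditions determine the number of chosen edges between each pair of consecutive levels, which gives (iii). ∎

Apply Lemma 13 in every ball, and call the resulting edge set $F'$. In each ball, pair every gate $u$ that lost its edge to the ball with a gate $z$ that gained one. Both gates are clean, and they lie in the same class. For each pair, independently choose a bridge from $u$ to $z$ with respect to the original 2-factor $F$.

A segment of $F$ is *good* if it is a path with at most $L$ vertices that avoids all balls. A bridge is *proper* if its $F$-edges lie in distinct good segments. Every vertex of a bridge except $u$ lies on one of its $F$-edges, and the segment of $u$ is not good. So a proper bridge is a path that avoids all balls. Two bridges *conflict* if both are proper and they have $F$-edges in a common segment.

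We shall use the following observation.

**(∗)** If a test at a ball $B$ succeeds, then no vertex obtained in steps 1–3 projects into $B$, or to within distance $\rho+1$ of another centre.

The first assertion follows from injectivity. For the second, suppose a lift of another centre lies within distance $\rho+1$ of such a vertex. It must lie in the same cone, since otherwise the two centres would be within distance $2\rho+2$. It is therefore added in step 4. Its segment in the cone is infinite, so the test fails.

**Lemma 14.** With positive probability, all bridges are proper and no two conflict.

*Proof.* Consider the bridge $\beta$ from $u$ to $z$ at a ball $B$.

*Properness.* The edge from $u$ to $B$ is in $F$, and the edge from $z$ to $B$ is not. So both free walks go downward and stay in their cones. They are among the walks in step 1 of the probes. Their $F$-edges lie in distinct segments of $\mathbb T$, each contained in one of the two cones. If the test of $\{u,z\}$ succeeds, these segments project to distinct good segments, by injectivity and (∗). Lemma 9(ii) now gives
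$$\mathbb P(\beta\text{ is not proper})\le6\theta .$$

*Conflicts at the same ball.* Apply Lemma 9(ii) to both bridges. If free walks from two different gates have $F$-edges in a common good segment, the test of those two gates fails. So each such conflict has probability $O(\theta)$. There are at most $d^{\rho+1}=T^{O(1)}$ bridges at $B$.

*Conflicts with other balls.* For $w\in V(Y)$, run two alternating walks of length $6T$ from $w$, one of each type. Let $\phi(w)$ be their expected total number of visits to gates of other balls before they enter $B$.

A proper bridge avoids $B$, and each gate is an end of at most one bridge. By Lemma 9(ii) and (A2),
$$\sum_{\beta'\text{ at other balls}}\mathbb P(\beta'\text{ is proper and contains }w)\le C\phi(w).$$
Use independence and apply Lemma 9(ii) to $\beta$. The sum of the probabilities that $\beta$ conflicts with a bridge at another ball is then at most
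$$C\,\mathbb E\sum_w\phi(w),$$
where $w$ ranges over the vertices of $Y$ in good segments that contain an $F$-edge of a free walk of $\beta$.

There are $O(TL)$ such vertices. Their lifts are added in step 2 of the probes of $u$ and $z$, and step 3 runs the walks that define $\phi(w)$. These walks make $O(T^2L)$ visits in total. By (∗), none is a visit to a gate of another ball unless the test of $\{u,z\}$ fails. The last display is therefore $O(T^2L\theta)$.

Altogether, the bad events involving any one bridge have total probability at most $T^{O(1)}\theta<1/8$. Each bad event involves at most two bridges, so (F3) applies. ∎

Fix bridges as in Lemma 14. They are disjoint paths that avoid the balls. Let $F^*$ be the symmetric difference of $F'$ with all of them. Each bridge raises the degree of its first vertex by one, lowers that of its last vertex by one, and preserves all other degrees. Only free edges have changed, so $F^*\in\Omega$.

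We show that every cycle of $F^*$ meets $H$.

First, let $x$ be a clean gate whose edge to its ball lies in $F$. The test of $\{x\}$ succeeds with positive probability. By (∗), following $F$ from $x$ away from the ball therefore leads to a port without meeting any ball. This path is not part of a good segment, so no bridge removes any of its edges. Hence $x$ is connected to $H$ in $F^*$. This covers, in particular, the first vertex of every bridge.

Every other vertex of a bridge lies on a good segment. That segment loses exactly one edge, and both remaining pieces are attached to ports. So these vertices are also connected to $H$ in $F^*$. They include all gates that gained an edge to their ball.

Now suppose that a cycle of $F^*$ misses $H$. By the last two paragraphs, it avoids all bridges and never enters a ball through a clean gate. By Lemma 13(ii), each of its passages through a ball is a path of $F$ avoiding the centre. So it is a stray cycle of $F$ containing no centre, which contradicts Lemma 12.

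Thus every cycle of $F^*$ meets $H$, and Lemma 5 gives a Hamilton cycle. ∎

## 8. Proofs of the corollaries

*Proof of Corollary 2.* The graph $\widetilde X$ is connected and vertex-transitive. Let $N$ be its order and $\delta$ its diameter. Then $\delta\le3\operatorname{diam}X+1$, since in the non-bipartite case every vertex of $X$ lies on an odd closed walk of length at most $2\operatorname{diam}X+1$.

We recall the standard bound on its spectral gap. Choose a uniform geodesic between each ordered pair of vertices. Every edge orbit has at least $N/2$ edges, so each edge is used at most $2N\delta$ times in expectation. For $\psi$ of sum zero, Cauchy–Schwarz gives
$$2N\|\psi\|^2=\sum_{u,v}(\psi(u)-\psi(v))^2\le2N\delta^2\,\mathcal E(\psi).$$
So Theorem 1 applies with $\gamma=\delta^{-2}$. The last assertion follows from $n\le d^{\operatorname{diam}X+1}$, the case of diameter one being trivial. ∎

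*Proof of Corollary 3.* In each case we apply Corollary 2.

(a) By the Moore bound, the degree is bounded in terms of $c$ for large $|G|$. Breuillard and Tointon [5] proved that, for every $\varepsilon>0$, every connected Cayley graph of a sufficiently large nonabelian finite simple group has diameter at most $|G|^\varepsilon$. Take $\varepsilon$ small in terms of $c$.

(b) By [4, 21], every connected Cayley graph of $G$ has diameter at most $(\log|G|)^A$, where $A$ depends only on the rank.

(c) The following statements hold with probability tending to one; see also [16, Proposition 3 and its proof]. The two elements generate $G$. In bounded rank, the girth is at least $c\log|G|$ [9], so (b) applies. For $G=A_m$, the girth is at least $cm^{1/3}$ [8] and the diameter is at most $m^2(\log m)^{O(1)}$ [11]. Corollary 2 then requires only girth $O((\log m)^2)$. ∎

**An example among cubic symmetric graphs.** The group $\mathrm{PSL}_2(\mathbb Z)\cong\mathbb Z_2*\mathbb Z_3$ acts regularly on the arcs of the cubic tree. For a large prime $p$, the quotient by the principal congruence subgroup of level $p$ is a cubic symmetric graph. Words of length $\ell$ in the two generators have entries of size $e^{O(\ell)}$, so its girth is at least $c\log p$. Its diameter is $(\log p)^{O(1)}$ by [4, 21]. By Corollary 2, it is Hamiltonian for all sufficiently large $p$.

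We do not know whether, for fixed $d$ and $\gamma$, a sufficiently large constant girth suffices in Theorem 1.

## References

1. B. Alspach, Y.-P. Liu, C.-Q. Zhang, Nowhere-zero 4-flows and Cayley graphs on solvable groups, *SIAM J. Discrete Math.* 9 (1996).
2. B. Bedert, N. Draganić, A. Müyesser, M. Pavez-Signé, The Lovász conjecture holds for moderately dense Cayley graphs, arXiv:2603.08675.
3. D. Bradač, O. Janzer, Hamiltonicity of regular sublinear expanders, arXiv:2605.15043.
4. E. Breuillard, B. Green, T. Tao, Approximate subgroups of linear groups, *Geom. Funct. Anal.* 21 (2011).
5. E. Breuillard, M. Tointon, Nilprogressions and groups with moderate growth, *Adv. Math.* 289 (2016).
6. D. Christofides, J. Hladký, A. Máthé, Hamilton cycles in dense vertex-transitive graphs, *J. Combin. Theory Ser. B* 109 (2014).
7. N. Draganić, R. Montgomery, D. Munhá Correia, A. Pokrovskiy, B. Sudakov, Hamiltonicity of expanders: optimal bounds and applications, *Forum Math. Pi* 14 (2026), e23.
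8. S. Eberhard, The trivial lower bound for the girth of $S_n$, arXiv:1706.09972.
9. A. Gamburd, S. Hoory, M. Shahshahani, A. Shalev, B. Virág, On the girth of random Cayley graphs, *Random Structures Algorithms* 35 (2009).
10. H. Glover, D. Marušič, Hamiltonicity of cubic Cayley graphs, *J. Eur. Math. Soc.* 9 (2007).
11. H. Helfgott, Á. Seress, A. Zuk, Random generators of the symmetric group: diameter, mixing time and spectral gap, *J. Algebra* 421 (2015).
12. J. Hyde, N. Morrison, A. Müyesser, M. Pavez-Signé, Spanning trees in pseudorandom graphs via sorting networks, *Proc. Amer. Math. Soc.* (2025).
13. M. Kochol, Snarks without small cycles, *J. Combin. Theory Ser. B* 67 (1996).
14. D. Kühn, D. Osthus, On Pósa's conjecture for random graphs, *SIAM J. Discrete Math.* 26 (2012).
15. K. Kutnar, D. Marušič, Odd extensions of transitive groups via symmetric graphs, arXiv:1608.07749.
16. M. Liebeck, A. Shalev, Girth, words and diameter, arXiv:1903.00748.
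17. E. Lubetzky, Y. Peres, Cutoff on all Ramanujan graphs, *Geom. Funct. Anal.* 26 (2016).
18. A. Lubotzky, R. Phillips, P. Sarnak, Ramanujan graphs, *Combinatorica* 8 (1988).
19. J. Ma, Z. Zhao, Linear circumference in vertex-transitive graphs, arXiv:2610.02053.
20. M. Morgenstern, Existence and explicit constructions of $q+1$ regular Ramanujan graphs for every prime power $q$, *J. Combin. Theory Ser. B* 62 (1994).
21. L. Pyber, E. Szabó, Growth in finite simple groups of Lie type, *J. Amer. Math. Soc.* 29 (2016).
22. R. Robinson, N. Wormald, Almost all regular graphs are Hamiltonian, *Random Structures Algorithms* 5 (1994).
23. M. Sampford, On sampling without replacement with unequal probabilities of selection, *Biometrika* 54 (1967).
24. A. Schrijver, Counting 1-factors in regular bipartite graphs, *J. Combin. Theory Ser. B* 72 (1998).
25. A. Schrijver, *Combinatorial Optimization: Polyhedra and Efficiency*, Springer, 2003.
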